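# The Gell-Mann–Brueckner formula for the electron gas in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the high-density expansion of the ground state energy of the three-dimensional electron gas predicted by Gell-Mann and Brueckner in 1957. It includes the logarithmic term and the constant term of the correlation energy per particle. The interaction is the Coulomb potential, and the thermodynamic limit is taken first.

## 1. The result

Consider fermions with $q$ spin states and Hamiltonian $-\frac12\sum_i\Delta_i+\sum_{i<j}|x_i-x_j|^{-1}$. Let $E(n)$ be the lowest energy of a grand-canonical state with density $n$, minus the Hartree energy of $n$. Lewin, Lieb and Seiringer [LLS2, Theorem 1] proved that the limit
$$e_{\rm UEG}(\varrho)=\lim |\mathcal O|^{-1}E(\varrho\,1_{\mathcal O}*\chi_d)\tag{1}$$
exists and is independent of the following choices. The set $\mathcal O$ is a cube or ball of diameter $\ell\to\infty$, and $\chi_d$ is a smooth radial mollifier at a scale $\ell^{-1}\ll d\ll\ell$. Csirik [Cs] proved that (1) equals the jellium ground state energy of Lieb and Narnhofer [LN].

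Put $k_F=(6\pi^2\varrho/q)^{1/3}$ and $L_k=\{p:|p|\le1<|p+k|\}$. For $k,t>0$ define
$$R_k(t)=\frac1{2k}\int_{-1}^1\frac{(1-y^2)(y+k/2)}{(y+k/2)^2+t^2}\,dy,\qquad R(t)=1-t\arctan\frac1t,$$
and set
$$C_{\rm ring}=\frac3{2\pi^3}\int_0^\infty\Big[R^2\big(\log R-\tfrac12\big)-2\int_0^\infty\big(R_k^2-1_{k\le1}R^2\big)\frac{dk}k\Big]dt,$$
$$C_{\rm ex}=\frac3{32\pi^5}\int_{\mathbb R^3}dk\iint_{L_k\times L_k}\frac{dp\,dp'}{|k|^2\,|k+p+p'|^2\;k\cdot(k+p+p')}.$$

**Theorem.** For every $q\ge1$ there is $\delta_0>0$ such that, as $\varrho\to\infty$,
$$\boxed{\frac{e_{\rm UEG}(\varrho)}{\varrho}=\frac{3k_F^2}{10}-\frac{3k_F}{4\pi}+\frac{q(1-\log2)}{2\pi^2}\log\frac{2q}{\pi k_F}+qC_{\rm ring}+C_{\rm ex}+O(k_F^{-\delta_0}).}$$

By [Cs], the same formula holds for jellium. For $q=2$ and $r_s=(3/4\pi\varrho)^{1/3}$, the three correlation terms are the familiar $0.0311\log r_s-0.047$ [GB, OMS]. Our exponent $\delta_0$ is small; the expected remainder is $O(r_s\log r_s)$.

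The theorem also applies to the non-uniform gas of Csirik and Laestadius [CL], where $q=1$ and we take $\hbar^2=\frac12$. For smooth positive periodic $\zeta$, their local density approximation says that $e_{\rm NUEG}(\varrho\zeta(\lambda\,\cdot))$ tends to the mean of $e_{\rm UEG}(\varrho\zeta)$ as $\lambda\to0$. The theorem evaluates this limit up to $o(\varrho)$.

**Previous results.** The logarithm was predicted by Macke [Ma], and the constant by Gell-Mann and Brueckner [GB].

- In the thermodynamic limit, Graf and Solovej [GS] proved the first two terms for jellium, with error $O(k_F^{1-c})$ per particle for a small $c>0$. See [LLS1] for the two-term expansion of (1).
- In the mean-field regime on a fixed torus, the correlation energy was studied in [HPR] and obtained for regular potentials in [BNPSS]. Christiansen, Hainzl and Nam [CHN] treated the Coulomb potential in that regime.
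- Benedikter, Lill, Porta and Schlein [BLPS] recently proved an upper bound in the thermodynamic limit, for mean-field coupling and potentials with $0\le\hat V\in C_c^\infty$.

To my knowledge, even the order of magnitude of the Coulomb correlation energy was open in the thermodynamic limit.

**Method.** We compute the structure factor of an exact ground state from its equations of motion, and then integrate over the coupling constant. This makes rigorous the physical route of Sawada [Sa] and Nozières–Pines [NP]. Bounding excitations by the kinetic energy, and doing so in position space, follows [HPR, FGHP].

The main new tool is an operator bound on the electrostatic potential (Lemma 5). It rules out rare regions in which the equations of motion would be nonlinear. Sections 3–5 treat a lattice model, where all operators are bounded. Section 6 returns to the continuum.

## 2. Scaling and the predicted energy

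Rescale lengths by $k_F$. Then $e_{\rm UEG}(\varrho)=\frac12k_F^5\,\mathfrak e(\alpha)$ with $\alpha=2/k_F$. Here $\mathfrak e(\alpha)$ is the limit (1) for kinetic energy $-\Delta$, interaction $\alpha/|x|$ and density $\rho_F=q/6\pi^2$.

Write $\int_k=(2\pi)^{-3}\int dk$, $v_C(k)=4\pi/k^2$ and $\Delta_k(p)=|p+k|^2-|p|^2$. Define
$$\Pi(k,u)=2q\int_{p\in L_k}\frac{\Delta_k(p)}{\Delta_k(p)^2+u^2},\qquad S_0(k)=q\int_{p\in L_k}1=\frac1\pi\int_0^\infty\Pi\,du.$$
Direct integration gives $\Pi(k,2|k|t)=\frac q{4\pi^2}R_{|k|}(t)$, and
$$S_0\lesssim\min(|k|,1),\qquad 0\le\Pi\lesssim\min\big((1+k^2)^{-1},k^2/u^2\big).\tag{2}$$
With $\Phi(x)=\log(1+x)-x$, let
$$\mathcal E(g)=\frac1{2\pi}\int_k\int_0^\infty\Phi(gv_C\Pi)\,du+\frac{qg^2}2\int_k\int_{p,p'\in L_k}\frac{v_C(k)v_C(k+p+p')}{\Delta_k(p)+\Delta_k(p')}.\tag{3}$$

**The exchange integral.** In the last integral, the region $|k|\sim\lambda$ contributes
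$$O(\min(\lambda,\lambda^{-3})).\tag{4}$$
This is clear for large $\lambda$. For $\lambda\lesssim1$, the $k$-integral of the numerator is $\lesssim\lambda(\lambda+|p+p'|)^{-2}$. The denominator is at least the sum of the hole energies $1-p^2$ and $1-p'^2$, and both are $O(\lambda)$. Integration over $p,p'$ gives $O(\lambda^2(1+|\log\lambda|))$.

The integral is symmetric under $k\mapsto-(k+p+p')$, so (4) also holds for the region $|k+p+p'|\sim\lambda$. By (2) and (4), $|\mathcal E(g)|+|g\mathcal E'(g)|\lesssim g^2\log(1/g)$ for small $g$.

We shall prove
$$\mathfrak e(\alpha)=\tfrac35\rho_F+\frac\alpha2\int_kv_C(S_0-\rho_F)+\mathcal E(\alpha)+O(\alpha^{2+\delta_0}).\tag{5}$$

**Why (5) implies the theorem.** The second term is Dirac's exchange energy $-3\alpha\rho_F/4\pi$. With $a=q\alpha/\pi$, the first term of $\mathcal E(\alpha)$ is
$$\frac1{2\pi^3}\int_0^\infty\!\!\int_0^\infty k^3\,\Phi(aR_k/k^2)\,dk\,dt.$$
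For $k\ge1$, replacing $\Phi(x)$ by $-x^2/2$ costs $O(a^3)$.

For $k\le1$, write $R_k=\int_0^\infty\frac{\mu_k(y)\,y}{y^2+t^2}dy$, where
$$2k\mu_k(y)=(1-(y-k/2)^2)_+-(1-(y+k/2)^2)_+.$$
Since $\mu_k=y1_{y\le1}$ outside $|y-1|\le k/2$, we have $|R_k-R|\lesssim k/(1+t^2)$. Also $|\Phi'(x)+x|\le x^{5/4}$. Hence replacing $\Phi(aR_k/k^2)-\Phi(aR/k^2)$ by its quadratic part costs $O(a^{9/4})$. Finally,
$$\int_0^1k^3\Phi(b/k^2)\,dk=\frac{b^2}4\big(\log b-\tfrac12\big)+O(b^3),\qquad\int_0^\infty R^2dt=\frac\pi3(1-\log2).$$
Multiplying (5) by $k_F^2/2\rho_F=12\pi^2/q\alpha^2$ gives the theorem.

## 3. The lattice model

### 3.1 Definitions

Let
$$P=\alpha^{-\varepsilon},\quad B=P^3,\quad g\in[\alpha/P,2\alpha],\quad\kappa=\sqrt g,\quad 0<m^2\le\alpha P^{-5}.$$

We write $X\lesssim Y$ for $X\le CY$, with $C$ independent of $\alpha,g,m$ and the volume. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\lesssim P^CY$ **with an exponent independent of $\varepsilon$**. For example, $\log(1/\alpha)\prec1$.

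Only finitely many exponents occur. At the end we fix $\varepsilon$ so small that each fixed positive power of $\alpha$ gained below outweighs all the powers of $P$ lost. Then we take $\alpha$ small.

The side length $L$ tends to infinity first, at fixed $\alpha,g,m$. On a torus, $\int_k$ means $L^{-3}\sum_k$. We omit errors that vanish as $L\to\infty$.

**Interaction.** Fix a radial Schwartz function $\eta\ge0$ with $\int\eta=1$, such that $\hat\eta\ge0$ is supported in the unit ball. Put $\eta_P=P^3\eta(P\,\cdot)$ and
$$\hat v(k)=\frac{4\pi\hat\eta(k/P)}{k^2+m^2}.$$
Then $v\ge0$ pointwise. Potentials on a torus are periodized. Fix also a smooth even cutoff $\theta$, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

**Dispersion.** Choose a smooth real function $M$, equal to $1$ on $[-3,3]$ and supported in $[-5,5]$, with $\sum_jM(t+8j)^2=1$, as for the Meyer wavelet. Choose a smooth $8$-periodic function $\xi_1$ such that
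$$\xi_1(t)=t^2\ \text{ on }[-2,2],\qquad \xi_1(t)\ge\sum_j(t+8j)^2M(t+8j)^2.$$
By a generic choice, we arrange that $\xi_1''$ and $\xi_1'''$ have no common zero. On $\mathbb T=\mathbb R^3/8B\mathbb Z^3$ put $\xi(p)=B^2\sum_i\xi_1(p_i/B)-1$. Thus $\xi=p^2-1$ for $|p|\le2B$. From now on $\Delta_k(p)=\xi(p+k)-\xi(p)$.

**Hamiltonian.** We work in the full Fock space over $\Lambda=\frac\pi{4B}\mathbb Z^3/L\mathbb Z^3$. The integral $\int_\Lambda dx$ is the sum weighted by the cell volume. Spin indices are suppressed, and summed in bilinear expressions. The operator $a(x)=L^{-3/2}\sum_pe^{ipx}a_p$ has norm $\prec1$.

Let $\Omega$ be the Fermi sea $\{|p|\le1\}$, with state $\omega_0$ and density $\bar\rho\to\rho_F$. Put $c_p=a_p$ for $|p|>1$ and $c_p=a_p^*$ otherwise. For an operator $F$ with translates $F(x)$, let $F_k=L^{-3/2}\int_\Lambda e^{-ikx}F(x)dx$. Define $\rho(x)=a^*(x)a(x)-\bar\rho$ and
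$$H=H_0+V,\qquad H_0=\sum_p|\xi(p)|c_p^*c_p,\qquad V=\frac g2\sum_k\hat v(k)\rho_k^*\rho_k.$$
Up to a constant, $H_0=\sum_p\xi(p)a_p^*a_p$.

Let $e_L(g)=L^{-3}\inf\operatorname{spec}H$ and $K=H-L^3e_L(g)\ge0$. The *ground state* $\omega$ is the normalized projection onto $\ker K$. Put $S(k)=\omega(\rho_k^*\rho_k)$ and $e_1=\frac12\int_k\hat vS_0$.

**Proposition 1.** For $g\in[\alpha/2,2\alpha]$,
$$\liminf_{L\to\infty}e_L(g)\ge ge_1+\mathcal E(g)-C\alpha^2/P.$$
If $m\le\alpha^3$, then also $\limsup_{L\to\infty} e_L(g)\le ge_1+\mathcal E(g)+C\alpha^2/P$. In that case there is $k_0\in(0,\kappa]$, independent of $m$, such that
$$I:=\frac g2\int_{|k|\le k_0}\hat vS\lesssim g^2/P.\tag{6}$$

### 3.2 States with few excitations

In this subsection $\omega$ is any translation-invariant state commuting with the particle number. Write $\omega(X)=\langle\Psi,X\Psi\rangle$, where $\Psi$ is the square root of its density matrix, regarded as a Hilbert–Schmidt vector. Set
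$$h=g^2+L^{-3}\omega(H_0),\qquad h(U)=\int_{p\in U}(|\xi|+g)\,\omega(c_p^*c_p).$$
Splitting at $|\xi|=\min(h^{1/2},1)$ gives
$$\int_p\omega(c_p^*c_p)\lesssim h^{1/2}+h,\qquad h(U)\lesssim h.\tag{7}$$

Let $c(f)=L^{-3/2}\sum_pf(p)c_p$, where $f$ is supported in one spin component and on one side of the Fermi sphere. Then $\|c(f)\|^2=\int_p|f|^2$ and $\|c(f)\Psi\|^2=\int_p|f|^2\omega(c_p^*c_p)$.

**Lemma 2.** Let $U\subset\{|p|\le1/g\}$. Suppose that $U\cap\{|\xi|\le2^jg\}$ has measure at most $w2^jg$ for all $j\ge0$. If $|f|,|f'|\le1_U$, then
$$\|c(f)c(f')\Psi\|^2\lesssim\log(1/g)\,w\,h(U).$$

*Proof.* Split $f$ and $f'$ over the shells $U_0=U\cap\{|\xi|\le g\}$ and $U_j=U\cap\{2^{j-1}g<|\xi|\le2^jg\}$. For a pair of shells $i\le j$, anticommute the operator of shell $j$ to the right. The term is then bounded by $C(w2^ig)^{1/2}(h(U_j)/2^jg)^{1/2}$. Sum over $i\le j$, and apply Cauchy–Schwarz to the $O(\log(1/g))$ values of $j$. ∎

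The bounds (7) and Lemma 2 also hold on the continuum torus, with $\xi=p^2-1$.

Now assume $h\prec1$. A *monomial* is a product of two or four operators $c(f)$, $c(f)^*$ with $|f|\le1$, with the creation operators on the left. A *field* $F$ is a linear combination of monomials. Let $|F|$ be the infimum of the sum of the moduli of the coefficients, and let $F^+$ be the part containing only creation operators. For $\kappa\le\lambda\lesssim P$ put
$$\|F\|_\lambda^2=\int_{|k|\le\lambda}\|F_k\Psi\|^2,\qquad s_\lambda^2=h+\lambda^3h^{1/2}.$$
We write $\|F\|_{\lambda,0}$ for the same seminorm with $\Omega$ in place of $\Psi$.

**Lemma 3.** Let $F,G$ be fields with $|F|,|G|\le1$.

(a) We have $\|F-F^+\|_\lambda\prec s_\lambda$, $\ \|F\|_\lambda\prec\|F\|_{\lambda,0}+s_\lambda$, and
$$\int_{|k|\le\lambda}|(\omega-\omega_0)(F_k^*G_k)|\prec s_\lambda\big(s_\lambda+\|F\|_{\lambda,0}+\|G\|_{\lambda,0}\big).$$

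(b) If $F=c(f)c(f')$ or $F=c(f)^*c(f')$, with $f,f'$ as in Lemma 2, then $\|F\|_\lambda^2\prec(w+\lambda^3/g)h(U)$.

(c) Let $F,G$ be quadratic. Let $\mu$ be supported in $|k|\le\lambda$, with $\|\check\mu\|_{L^1(\Lambda)}\le1$. Wick ordering splits $\int_k\mu\,\omega(F_k^*G_k)$ into its value in $\omega_0$ and three kinds of terms:

- *one-body* terms, with one contraction, which are $O_\prec(\lambda^3h^{1/2})$;
- *anomalous* terms, with four creation or four annihilation operators, which are $O_\prec\big(h^{1/2}(\|F^+\|_\lambda+\|G^+\|_\lambda)\big)$;
- the other quartic terms, which are $O_\prec(h^{1/2}s_\lambda)$.

*Proof.* The function $k\mapsto\omega(F_k^*G_k)$ is the Fourier transform of $\omega(F^*G(x))$. We Wick-order this product and use three facts.

1. A nonempty product of contractions $\{c(f),c(f')^*(x)\}$ has Fourier transform $\prec1$ in $L^\infty$.
2. By Parseval, the Fourier transform of $\langle X(x)\Psi,X'\Psi\rangle$ has $L^1$ norm at most $\|X\Psi\|\|X'\Psi\|$.
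3. For a product $X$ of annihilation operators, $\|X\Psi\|\prec h^{1/4}$ if there is one factor, and $\|X\Psi\|\prec h^{1/2}$ if there are at least two. This follows from (7) and Lemma 2.

Let $F,G$ be pure creation monomials. The fully contracted term is the value in $\omega_0$. The uncontracted term is $\prec h$ in $L^1$. Every other term is $\prec h^{1/2}$ in $L^\infty$, since a positive even number of operators remains. Hence, for general fields,
$$\int_{|k|\le\lambda}\big|\omega\big((F_k^+)^*G_k^+\big)-\omega_0(F_k^*G_k)\big|\prec s_\lambda^2.$$

A monomial $F$ with at least two annihilation operators has $\|F\|_\lambda^2\prec h$. If $F=X^*c(f)$ has exactly one, majorize $1_{|k|\le\lambda}$ by $\theta(|k|/\lambda)$, whose inverse Fourier transform is bounded in $L^1$. In $F^*F(x)$, the term with $X$ fully contracted contributes $\prec\lambda^3\|c(f)\Psi\|^2$. Every other term has at least two creation and two annihilation operators, so its expectation is $\prec h$ uniformly in $x$.

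These bounds and Cauchy–Schwarz give (a). The same computation gives (b), using Lemma 2 and $\|c(f)\Psi\|^2\le h(U)/g$.

In (c), conservation of number and momentum gives $\omega(c_pc_{p'})=0$. The one-body terms are therefore covered by facts 1–3. Terms of type $c^*c^*cc$ are $\prec h$ uniformly in $x$. Up to adjoints, each remaining term is a product of two quadratic monomials, the right one of type $cc$. Apply Cauchy–Schwarz in $k$, and then (a). ∎

### 3.3 A priori bounds

From here to the end of Section 5, $\omega$ is the ground state. Put $\psi_\lambda(k)=\theta(|k|/2\lambda)-\theta(|k|/\lambda)$, which is supported in $\lambda\le|k|\le4\lambda$.

**Lemma 4.** We have $h\prec g^2$, and $\int_{|k|\le\sigma}\hat vS\prec\sigma^2$ for $\kappa\le\sigma\lesssim P$.

*Proof.* The inequality $\omega(H)\le\omega_0(V)$ first gives $h\prec1$. By (2), $\|\rho\|_{\lambda,0}\lesssim\lambda^2$. So Lemma 3 gives
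$$\Big|\int_k\hat v\psi_\lambda(S-S_0)\Big|\prec\lambda^{-2}h+h^{1/2}.$$
Sum over $\lambda=\sigma,2\sigma,\dots\le P$ and use $\omega(H)\le\omega_0(V)$ again:
$$h+g\int_{|k|\le\sigma}\hat vS\prec g\sigma^2+g\sigma^{-2}h+gh^{1/2}.$$
Taking $\sigma=\kappa P^C$ with $C$ large absorbs the middle term and gives $h\prec g^2$. The same inequality then gives the second claim. ∎

In particular,
$$\int_p\omega(c_p^*c_p)\prec g,\qquad s_\lambda\prec g+\kappa\lambda^{3/2}\prec\kappa\lambda.\tag{8}$$
Since $\rho_k$ commutes with $V$, we also have the sum rule
$$\langle\rho_k\Psi,K\rho_k\Psi\rangle+\langle\rho_k^*\Psi,K\rho_k^*\Psi\rangle=\omega([\rho_k^*,[H_0,\rho_k]])\prec k^2.\tag{9}$$

## 4. Linearizing the equations of motion

### 4.1 The electrostatic potential

For $x$ in the continuum torus, let $\varphi(x)=g\int_\Lambda v(x-y)\rho(y)\,dy$. These operators commute with each other and with $V$.

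**Lemma 5.** For every $x$, the operator inequality $\varphi(x)^2\le K+Cg^{1/30}$ holds.

The proof is a many-body version of the maximum principle of Thomas–Fermi theory. A positive maximum of the potential requires excess charge. In a ground state, however, a positive potential expels charge.

*Proof.* **Step 1: making the potential almost deterministic.** Let $x_0$ minimize $\inf\operatorname{spec}(H-\varphi(x)^2)$. Call the minimum $E'$, and put $\varphi_0=\varphi(x_0)$.

Apply the IMS localization formula to a corresponding ground state, with a partition of unity in the variable $\varphi_0$ at scale $g^{1/4}$. A hop from $y$ to $y+z$ changes $\varphi_0$ by $g(v(x_0-y-z)-v(x_0-y))$. The sum over $y$ of the squares of these changes is $\prec g^2|z|^2\int_kk^2\hat v^2\prec g^2|z|^2$. The hopping amplitudes decay rapidly, so the localization error is $\prec g^{3/2}$.

Thus, for some $s\in\mathbb R$, the operator
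$$H'=H-\varphi_0^2+g(\varphi_0-s)^2$$
has ground state energy at most $E'+\tau$, where $0\le\tau\prec g^{3/2}$. Let $\Theta$ be a ground state of $H'$, and let $\mathbb E$ denote expectation in $\Theta$. The definition of $E'$ gives
$$\mathbb E(\varphi_0-s)^2\le\tau/g,\qquad \mathbb E\varphi(x)^2\le\mathbb E\varphi_0^2+\tau\quad\text{for all }x.\tag{10}$$
Moreover, $E'\ge L^3e_L(g)-\mathbb E\varphi_0^2-\tau$. It therefore suffices to prove $|s|<\delta:=g^{1/60}$. Suppose that $|s|\ge\delta$.

**Step 2: the maximum principle.** We have
$$(-\Delta+m^2)\varphi=4\pi g\,r,\qquad r(x)=\int_\Lambda\eta_P(x-y)\rho(y)dy.$$
By Poisson summation, the lattice integrals of translates of $\eta_P$ and $m^2v$ are $1$ and $4\pi$. Hence $\|r\|\prec1$ and $\|\Delta\varphi\|\prec g$.

Apply the interior estimate $\|\nabla U\|_\infty\lesssim\kappa\|U\|_\infty+\kappa^{-1}\|\Delta U\|_\infty$ to $U(x)=\varphi(x)\Theta$. With (10), it gives
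$$\|(\varphi(x)-s)\Theta\|\prec g^{1/4}(1+|s|)(1+|x-x_0|).\tag{11}$$
In particular, $\mathbb E\varphi_0\varphi(x)\ge0$ for $|x-x_0|\le1$.

By (10), $2\mathbb E\varphi_0(\varphi(x)-\varphi_0)\le\tau$. Average this over the sphere $|x-x_0|=1$ and use Green's formula. We obtain $2g\,\mathbb E\varphi_0\bar r\ge-\tau$, where
$$\bar r=\int_{|x|\le1}(|x|^{-1}-1)\,r(x_0+x)\,dx.$$
Replacing $\varphi_0$ by $s$ gives
$$\operatorname{sgn}(s)\,\mathbb E\bar r\ge-O_\prec(g^{1/4}/\delta)=-O_\prec(\delta^{14}).\tag{12}$$

**Step 3: the charge has the opposite sign.** We have $[a(y),V]=(\varphi(y)+\frac12gv(0))a(y)$. Commuting $a(y)$ through $\varphi(x)$ shifts it by $gv(x-y)\prec g$. Put $a^\zeta(y)=L^{-3/2}\sum_p\zeta(p)e^{ipy}a_p$ and $K'=H'-\inf\operatorname{spec}H'$. Then (11) gives the pull-through estimate
$$\|K'a^\zeta(y)\Theta+a^{(\xi+s)\zeta}(y)\Theta\|\prec g^{1/4}(1+|s|)(1+|y-x_0|)\|\zeta\|_{C^5}.$$

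Suppose that $s\ge\delta$. Take a cutoff $\zeta$ equal to $1$ on $\{\xi\ge-\delta/4\}$ and to $0$ on $\{\xi\le-\delta/2\}$. The function $\zeta_t=e^{-t(\xi+s)}\zeta$ satisfies $\|\zeta_t\|_{C^5}\prec\delta^{-5}(1+t)^5e^{-t|s|/2}$. Integrate the derivative of $e^{-tK'}a^{\zeta_t}(y)\Theta$ over $t>0$. Since $K'\ge0$ on the whole Fock space,
$$\|a^\zeta(y)\Theta\|\prec\delta^{-11}g^{1/4}(1+|y-x_0|)=\delta^4(1+|y-x_0|).$$
On the other hand, $q\|a^{1-\zeta}(y)\|^2\le\rho_F-c\delta$. Hence
$$\operatorname{sgn}(s)\,\mathbb E\rho(y)\le-c\delta+O_\prec\big(\delta^4(1+|y-x_0|)\big).\tag{13}$$

If $s\le-\delta$, apply the same argument to $a^\zeta(y)^*$. Now take $\zeta=1$ on $\{\xi\le\delta/4\}$, $\zeta=0$ on $\{\xi\ge\delta/2\}$, and $\zeta_t=e^{t(\xi+s)}\zeta$. This bounds $\mathbb E\,a(y)a^*(y)$ from above and again gives (13).

Finally, $\bar r$ is $2\pi/3$ times an average of the $\rho(y)$, with weights of bounded first moment around $x_0$. So (13) contradicts (12). ∎

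### 4.2 Commutators with the interaction

For a lattice vector $z$, let $A^z(x)=a^*(x)a(x+z)$ and $\langle z\rangle=1+|z|$. For a family $f=(f_k)_{k\ne0}$ of smooth functions on $\mathbb T$, let
$$A_k(f)=L^{-3/2}\sum_pf_k(p)a_p^*a_{p+k},\qquad[f]=\sup_k\|f_k\|_{C^6},$$
$$\beta_k(f)=q\int_pf_k(p)\big(1_{|p|\le1}-1_{|p+k|\le1}\big).$$
Define the remainder $\mathcal R_k(f)$ by
$$[A_k(f),H]=A_k(\Delta_kf)+g\hat v(k)\beta_k(f)\rho_k+\mathcal R_k(f).\tag{14}$$
Dropping $\mathcal R$ is the random phase approximation. In the next statement, the integrals omit $k=0$.

**Lemma 6.** Let $\kappa\le\lambda\lesssim P$ and $\gamma=1/240$.

(a) $\|A(f)\|_\lambda\prec\lambda^2[f]$.

(b) $\displaystyle\int_{|k|\le\lambda}\big|(\omega-\omega_0)\big((A^{z'}_k)^*[A^z_k,V]\big)\big|\prec\langle z\rangle\,g\lambda^3(\kappa/\lambda)^{1/2}$.

(c) If $\lambda\le\kappa g^{-\gamma}$, then $\|\mathcal R(f)\|_\lambda\prec g^{3/2+\gamma}[f]$. The same holds for the adjoints $\mathcal R_k(f)^*$.

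*Proof.* Fourier expansion in $p$ gives $A_k(f)=\sum_z\hat f_k(z)A_k^z$, with $\sum_z\langle z\rangle^2\sup_k|\hat f_k(z)|\prec[f]$. So it suffices to treat $A^z$, allowing a factor $\langle z\rangle^2$. Adjoints are covered because $A^z(x)^*=A^{-z}(x+z)$.

The field $\tilde A^z=A^z-\omega_0(A^z)$ has $|\tilde A^z|\lesssim1$ and $\|\tilde A^z\|_{\lambda,0}\lesssim\lambda^2$. Lemma 3 and (8) give $\|\tilde A^z\|_\lambda\prec\lambda^2$, uniformly in $z$. This proves (a).

For $\kappa\le\sigma\lesssim P$, split $\hat v=\hat v_<+\hat v_>$ with $\hat v_<=\hat v\,\theta(|k|/\sigma)$. Split $V$ and $\varphi$ accordingly. Write $\nabla_z\varphi(x)=\varphi(x+z)-\varphi(x)$. For either part,
$$[A^z(x),V_\bullet]=a^*(x)\,\nabla_z\varphi_\bullet(x)\,a(x+z)=\omega_0(A^z)\nabla_z\varphi_\bullet(x)+\mathcal R^z_\bullet(x),$$
where
$$\mathcal R^z_\bullet=\nabla_z\varphi_\bullet\,\tilde A^z+g(v_\bullet(0)-v_\bullet(z))A^z.\tag{15}$$
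The modes of $\mathcal R^z_<+\mathcal R^z_>$ are exactly the remainders in (14).

*Long-range part.* Lemma 4 gives $\|\nabla_z\varphi_<\Psi\|\prec|z|g\sigma$. Moving $\nabla_z\varphi_<$ to the right in the commutator gives
$$\|[A^z,V_<]\Psi\|\prec\langle z\rangle g\sigma.\tag{16}$$
The same bound holds for $\Omega$.

*Short-range part.* The vector $\Omega$ is an eigenvector of $\int_\Lambda A^z(x)dx$ and of its adjoint. Hence $[A^z,V_>]$ and $\mathcal R^z_>$ have no constant term, and are fields. Since $\|\nabla_zv_>\|_1\lesssim|z|/\sigma$, both have norm $|\cdot|\prec\langle z\rangle g/\sigma$.

By (15), the four-excitation component of $\mathcal R^z_{>,k}\Omega$ is bounded by $Cg\|\widehat{\nabla_zv_>}\|_2$. Its two-excitation component is bounded by $Cg\|\hat v\|_1$. Both bounds are $\prec\langle z\rangle g$. Together with (2), this gives
$$\|\mathcal R^z_>\|_{\lambda,0}\prec\langle z\rangle g\lambda^{3/2},\qquad\|[A^z,V_>]\|_{\lambda,0}\prec\langle z\rangle g\lambda.\tag{17}$$

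For (b), take $\sigma=(\kappa\lambda)^{1/2}$. By (16), the long-range part contributes $\prec\langle z\rangle g\sigma\lambda^2$. By Lemma 3(a), (8) and (17), the short-range part contributes $\prec\langle z\rangle\,\kappa\lambda\cdot g\lambda^2/\sigma$. Both have the stated size.

For (c), take $\sigma=\kappa g^{-\gamma}$, so that $s_\sigma\prec g$. Then
$$\|\mathcal R^z_>\|_\sigma\prec\langle z\rangle(g\sigma^{3/2}+g^2/\sigma)\prec\langle z\rangle g^{3/2+\gamma}.$$
The last term of $\mathcal R_<^z$ in (15) contributes $\prec g\sigma^2$.

In the first term of $\mathcal R_<^z$, the modes $|k|\le\sigma$ do not change if $\tilde A^z$ is replaced by the field $b$ with $b_k=\theta(|k|/3\sigma)\tilde A^z_k$. We have $\|b\Psi\|\prec\sigma^2$. Fourier expansion of $\Delta_k$ gives $\|[b,H_0]\Psi\|\prec\sigma^3$. The bounds (16), (17) and Lemma 3 give $\|[b,V]\Psi\|\prec\langle z\rangle g\sigma$. Thus $\langle b\Psi,Kb\Psi\rangle\prec\langle z\rangle\sigma^5$, and Lemma 5 yields
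$$\sup_y\|\varphi(y)b\Psi\|\prec\langle z\rangle\sigma^2g^{1/60}.$$
Finally, $\nabla_z\varphi_<$ is the convolution of $\varphi$ with a kernel of $L^1$ norm $\lesssim|z|\sigma$. So
$$\|\nabla_z\varphi_<\,b\Psi\|\prec\langle z\rangle^2\sigma^3g^{1/60}=\langle z\rangle^2g^{3/2+\gamma}.\qquad∎$$

## 5. Proof of Proposition 1

We compute $\omega(V)$ in three ranges of momentum. Put $\nu=\omega(\rho(x))$ and $\delta n_p=(\omega-\omega_0)(a_p^*a_p)$, so that $\int_p\delta n_p=\nu$.

### 5.1 Large momenta

We claim that there is $k_1=\kappa P^{C}$, with $C\ge1$, such that for $\psi=1-\theta(|k|/k_1)$,
$$\frac g2\int_k\hat v\psi(S-S_0)=-g^2\int_k\hat v\psi\int_{p,p'\in L_k}\frac{q^2\hat v(k)-q\hat v(k+p+p')}{\Delta_k(p)+\Delta_k(p')}+O\Big(\frac{g^2}P+gP|\nu|\Big).\tag{18}$$

For now let $k_1\in[\kappa,1]$ and $Z\ge1$ be free. For $\lambda=k_1,2k_1,\dots\le P$, consider
$$V_\lambda=\frac g{2L^3}\sum_{k,p,p'}\hat v(k)\psi_\lambda(k)\,a^*_{p+k}a_p\,a^*_{p'}a_{p'+k}.$$
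Each summand changes $H_0$ by $D=\Delta_k(p)-\Delta_k(p')$. Define $V_\lambda^{\rm res}$ by inserting the factor $\theta(ZD/\lambda)$, and $Y_\lambda$ by inserting $(1-\theta(ZD/\lambda))/D$. Then $V_\lambda=V_\lambda^{\rm res}+[H_0,Y_\lambda]$. Since $\omega([H,Y_\lambda])=0$,
$$\omega(V_\lambda)=\omega(V_\lambda^{\rm res})+\omega([Y_\lambda,V]).\tag{19}$$

The function $D/\lambda$ is smooth in $(k/\lambda,p,p')$, with derivatives $\prec1$. Fourier expansion in $p,p'$ writes each of the two operators as $\sum_{z,z'}\sum_k\mu_{zz'}(k)(A_k^{z'})^*A_k^z$. The sum $\sum_{z,z'}\langle z\rangle\langle z'\rangle\|\check\mu_{zz'}\|_1$ is $\prec gZ^C\lambda^{-2}$ for $V_\lambda^{\rm res}$, and $\prec gZ^C\lambda^{-3}$ for $Y_\lambda$. All estimates below are per unit volume.

**The resonant term.** Apply Lemma 3(c). The non-anomalous quartic terms are $\prec Z^Cg^2\kappa/\lambda$.

Any contraction forces $p=p'$, hence $D=0$. So the constant and one-body terms are those of $V_\lambda$. Summed over $\lambda$, the one-body terms equal $\int_p\Sigma(p)\delta n_p$, where
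$$\Sigma(p)=\frac g2\int_k\hat v\psi\,\big(1-2\cdot1_{|p+k|\le1}\big).$$
This function is radial and $O(gP)$. Since $\int_U|k|^{-2}dk\lesssim|U|^{1/3}$, it differs from its value on the Fermi sphere by $O(g|\xi(p)|^{1/3})$. Hölder's inequality and (8) bound the one-body terms by $O(gP|\nu|)+O_\prec(g^{7/3})$.

In an anomalous term, $|D|$ is the sum of the four values of $|\xi|$. Write $\theta(u)=\int\vartheta(t)e^{(it-1)u}dt$ with $\vartheta\in L^1$. This factorizes the cutoff, and each $c(f)$ then has $|f|\le e^{-Z|\xi|/\lambda}$. The resulting pair creation field has $\|F^+\|_{4\lambda,0}^2\lesssim\lambda^4/Z$. By Lemma 3, the anomalous terms are $\prec g^2(Z^{-1/2}+\kappa/\lambda)$.

**The commutator term.** By Lemma 6(b), replacing $\omega$ by $\omega_0$ in $\omega([Y_\lambda,V])$ costs $O_\prec(Z^Cg^2(\kappa/\lambda)^{1/2})$.

Now $\omega_0([Y_\lambda,V])=-2\operatorname{Re}\langle V\Omega,Y_\lambda\Omega\rangle$, and $Y_\lambda\Omega$ consists of states with two particles and two holes. There are two direct pairings and two exchange pairings. They give the main term of (18), with $\psi$ replaced by $\psi_\lambda(1-\theta(ZD/\lambda))$ and $D=\Delta_k(p)+\Delta_k(p')$.

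Removing $\theta$ costs $O(g^2/Z)$. Indeed, $D\ge|\xi(p)|+|\xi(p')|$, and
$$\int_{|p|,|p'|\le1}\frac{1(|\xi(p)|+|\xi(p')|\le2\lambda/Z)}{|\xi(p)|+|\xi(p')|}\lesssim\frac\lambda Z,\qquad\sup_{k'}\int_k\hat v(k)\psi_\lambda(k)\hat v(k+k')\lesssim\frac1\lambda.$$

Apart from $O(gP|\nu|)$, the total error is $O_\prec\big(g^2Z^{-1/2}+g^2Z^C(\kappa/k_1)^{1/2}\big)$. Choose $Z$, and then $k_1/\kappa$, to be large fixed powers of $P$. This proves (18).

### 5.2 Small momenta

Let $k_0\le\kappa$. For $0<|k|\le k_0$ take $f_k=\Delta_k/|k|$. Then $[f]\prec1$, $[\Delta f]\prec k_0$ and $\beta_k(f)=2\bar\rho|k|$. By (14),
$$2\bar\rho\,g\hat v|k|\,\rho_k\Psi=-KA_k(f)\Psi-A_k(\Delta_kf)\Psi-\mathcal R_k(f)\Psi.$$
On the spectral subspace $K\le k_0$, apply Lemma 6. On its complement, (9) gives $\|1(K>k_0)\rho_k\Psi\|^2\prec k^2/k_0$. Hence
$$g^2\int_{|k|\le k_0}k^2\hat v^2S\prec g^2k_0^2+g^{3+2\gamma}.$$

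Lemma 5 also gives $g^2\int_k\hat v^2S=\|\varphi\Psi\|^2\lesssim1$. Since $\hat v\lesssim(k^2+m^2)\hat v^2$ for $|k|\le k_0$,
$$I\prec gk_0^2+g^{2+2\gamma}+m^2/g.$$
Fix $k_0=\kappa P^{-C}$ with $C$ large. Then $gk_0^2\le g^2/P$. Moreover, (6) holds for all $g\in[\alpha/P,2\alpha]$ when $m\le\alpha^3$.

### 5.3 Momenta at the screening scale

Let $\mathcal K=\{k_0<|k|\le2k_1\}$. On this set $|k|\prec\kappa$ and $\kappa\prec|k|$. We show that
$$g\int_{\mathcal K}\hat v\,|S-S_{\rm RPA}|\lesssim\frac{g^2}P,\qquad S_{\rm RPA}=\frac1\pi\int_0^\infty\frac{\Pi}{1+g\hat v\Pi}\,du.\tag{20}$$
Let $Z\in[10,g^{-1/20}]$ be a new free parameter.

**Step 1: nearly static excitations.** Let $T_k=A_k(\theta(Z\Delta_k/\kappa))$. We claim that
$$\int_{\mathcal K}\|T_k\Psi\|^2\prec\kappa^4Z^{-1/2}.\tag{21}$$

Split $T_k=T_k^++T_k^0+T_k^-$ into parts of type $c^*c^*$, $c^*c$ and $cc$. Every particle–hole annihilation operator $X$ satisfies $[X,X^*]\le\|X^*\Omega\|^2$. Hence
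$$\|T_k^+\Psi\|^2\le C\kappa/Z+\|T_{-k}^-\Psi\|^2.$$
It remains to treat $T'=T^0$ and $T'=T^-$.

Tile $\mathbb T$ by cubes $Q$ of side comparable to $1/Z$. Let $Q^*$ be the concentric cube with three times the side, and put
$$w_Q=\int_{Q^*}\frac{dp}{Z^{-1}+|\xi(p)|}.$$
Lemma 2 applies to $U=Q^*$ with $w\lesssim w_Q$. For shells of width at least $1/Z$, this is Chebyshev's inequality. A shell of smaller width $d$ meets $Q^*$ in measure $\lesssim dZ^{-2}$, and only if $w_Q\gtrsim Z^{-2}$. Also $k_1^3/g\prec w_Q$.

Let $T'_{k,Q}$ be the part of $T'_k$ with $p\in Q$. Then $p+k\in Q^*$. Writing $\theta$ as a Fourier integral factorizes the cutoff into phases, so Lemma 3(b) gives
$$\int_{\mathcal K}\|T'_{k,Q}\Psi\|^2\prec w_Qh(Q^*).$$

For a given $k$, a cube contributes only if $|k\cdot\nabla\xi|/|k|\prec1/Z$ on $Q^*$. In $\{|p|\le2\}$ this condition defines a slab, on which $(Z^{-1}+|\xi|)^{-1}$ has integral $\prec Z^{-1}\log Z$. In the rest of $\mathbb T$ it defines a set of measure $\prec Z^{-1/2}$. To see this, integrate first in a coordinate with $|k_i|\ge|k|/\sqrt3$, and use that $\xi_1'$ has only nondegenerate critical points.

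So the contributing cubes have $\sum w_Q\prec Z^{-1/2}$. By Cauchy–Schwarz,
$$\int_{\mathcal K}\|T'_k\Psi\|^2\prec Z^{-1/2}\sum_Qw_Q^{-1}\int_{\mathcal K}\|T'_{k,Q}\Psi\|^2\prec Z^{-1/2}h.$$
This proves (21).

**Step 2: spectral weight at low energy.** Take $f_k=(1-\theta(Z\Delta_k/\kappa))/\Delta_k$. Then $[f]\prec Z^C/\kappa$ and $\beta_k(f)\ge0$. By (14),
$$(1+g\hat v\beta_k(f))\rho_k\Psi=T_k\Psi-KA_k(f)\Psi-\mathcal R_k(f)\Psi.$$
Put $u_*=\kappa Z^{-C'}$ with a sufficiently large fixed $C'$. Lemma 6 and (21) give
$$\int_{\mathcal K}\|1(K\le u_*)\rho_k\Psi\|^2\prec\kappa^4(Z^{-1/2}+Z^Cg^\gamma).\tag{22}$$

**Step 3: the response function.** For $u\in[u_*/Z,\kappa Z]$, define
$$\mathcal G(X)=\langle X^*\Psi,(K-iu)^{-1}\rho_k^*\Psi\rangle+\langle\rho_k\Psi,(K+iu)^{-1}X\Psi\rangle.$$
Since $K\Psi=0$, we have $\mathcal G([X,H]-iuX)=\omega([X,\rho_k^*])$.

Take $X=A_k(f)$ with $f_k=(\Delta_k-iu)^{-1}$. Then $[f]\prec Z^C/\kappa$ and $\beta_k(f)=\Pi(k,u)$. By (14),
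$$(1+g\hat v\Pi)\,\mathcal G(\rho_k)=\Pi+\int_p\big(f_k(p)-f_k(p-k)\big)\delta n_p-\mathcal G(\mathcal R_k(f)).$$
The integral over $p$ is $\prec Z^Cg$ by (8). For the last term use
$$|\mathcal G(\mathcal R_k)|\le u^{-1}S(k)^{1/2}\big(\|\mathcal R_k\Psi\|+\|\mathcal R_k^*\Psi\|\big).$$
Since $\int_{\mathcal K}S\prec\kappa^4$, Lemma 6(c) gives
$$\int_{\mathcal K}\Big|\mathcal G(\rho_k)-\frac\Pi{1+g\hat v\Pi}\Big|\prec Z^C\kappa^3g^\gamma.\tag{23}$$

Let $\mu_k$ be the sum of the spectral measures of $K$ in the vectors $\rho_k\Psi$ and $\rho_k^*\Psi$. Its mass is $2S(k)$, and $\operatorname{Re}\mathcal G(\rho_k)=\int\frac E{E^2+u^2}d\mu_k(E)$. Moreover,
$$0\le1-\frac2\pi\int_{u_*/Z}^{\kappa Z}\frac{E\,du}{E^2+u^2}\lesssim1(E\le u_*)+\frac1Z+\frac E{\kappa Z}.$$
Integrate (23) over $u$. The omitted frequencies are controlled by (22) and (9) for $S$, and by (2) for $S_{\rm RPA}$. We obtain
$$\int_{\mathcal K}|S-S_{\rm RPA}|\prec\kappa^4(Z^{-1/2}+Z^Cg^\gamma).$$
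Since $g\hat v\prec1$ on $\mathcal K$, taking $Z$ to be a large fixed power of $P$ proves (20).

### 5.4 Integration over the coupling constant

Put $x=g\hat v\Pi$. Then
$$\frac g2\hat v(S_{\rm RPA}-S_0)=-\frac1{2\pi}\int_0^\infty\frac{x^2}{1+x}du,$$
while the direct part of (18) is $-\frac1{2\pi}\int_k\psi\int_0^\infty x^2du$. By (2) and (4), each of the following changes costs $O(g^2/P)$.

- Replacing $x^2$ by $x^2/(1+x)$ in that direct part costs $O(g^3/k_1^2)$.
- Adding or removing the contributions of $S_0$ and $S_{\rm RPA}$ on $|k|\le k_0$ costs $O(gk_0^2)$.
- Replacing $\hat v$ by $v_C$ in $x^2/(1+x)$ costs $O(gm^2\log(1/m)+g^2P^{-2})$. Here we use that the derivative in $x$ is at most $\min(1,2x)$, and that $0\le v_C-\hat v\lesssim\frac{m^2}{k^2(k^2+m^2)}+P^{-2}$.
- Replacing $\psi$ by $1$ and $\hat v$ by $v_C$ in the exchange part of (18) costs $O(g^2(k_1+m+P^{-2}))$.

Combining (18) and (20) therefore gives
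$$L^{-3}\omega(V)=ge_1+g\mathcal E'(g)+I+O(g^2/P+gP|\nu|).$$
The zero mode gives $I\ge2\pi g\nu^2/m^2$. So the error involving $\nu$ is at most $I+CgP^2m^2$, and
$$-Cg^2/P\le L^{-3}\omega(V)-ge_1-g\mathcal E'(g)\le2I+Cg^2/P.\tag{24}$$

The function $e_L$ is concave, and $ge_L'(g)=L^{-3}\omega(V)$ for almost every $g$. At $g_0=\alpha/P$ we have $L^{-3}\omega(V)\le e_L(g_0)\le g_0e_1$. By (24), $e_L(g_0)=g_0e_1+O(g_0^2\log(1/\alpha))$.

Divide (24) by $g$ and integrate from $g_0$. The derivatives $e_L'$ are bounded uniformly in $L$, so Fatou's lemma applies as $L\to\infty$. Together with (6), this proves Proposition 1. ∎

## 6. Return to the continuum

We use the standard localization of fermionic states [HLS, Appendix A]. Given a number-conserving state with reduced density matrices $\gamma^{(n)}$ and a one-particle operator $0\le j\le1$, there is a number-conserving state with reduced density matrices $j^{\otimes n}\gamma^{(n)}j^{\otimes n}$.

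Let $\omega$ be a translation-invariant, number-conserving state on the continuum torus. Define $H_0$ and $h$ with $\xi=p^2-1$ and $g=\alpha$. If $\omega$ has density $\rho_\omega$, its kinetic energy per volume is
$$t(\omega)=\tfrac35\rho_F+L^{-3}\omega(H_0)+\rho_\omega-\rho_F.$$
Put $\mathcal U_U(\omega)=L^{-3}\omega\big(\sum_{i<j}U(x_i-x_j)\big)$.

### 6.1 The short-distance part of the potential

Let $W=|x|^{-1}-\eta_P*|x|^{-1}$. By Newton's theorem, $W\ge0$ and $W$ decays rapidly. By scaling, $\|W\|_1\lesssim P^{-2}$ and $\|W\|_2\lesssim P^{-1/2}$. If $\hat v_0$ denotes $\hat v$ at $m=0$, then $v_C=\hat W+\hat v_0$. As $L\to\infty$,
$$\mathcal U_W(\omega_0)\to\tfrac12\hat W(0)\rho_F^2+\tfrac12\int_k\hat W(S_0-\rho_F).$$

**Lemma 7.** We have $\alpha(\mathcal U_W(\omega)-\mathcal U_W(\omega_0))\ge-CP^{-1/4}h$. If $\omega$ occupies only momenta $|p|\lesssim B$, the left side is also at most $CP^{-1/4}h$.

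*Proof.* Write $a(x)=c_+(x)+c_-(x)^*$, where $c_+$ annihilates particles and $c_-$ annihilates holes. Then $\|c_-(x)\|\lesssim1$. Splitting $c_+$ at $|p|=2$ and using Lemma 2 gives
$$\|c_-(y)c_+(x)\Psi\|^2\lesssim h\log(1/\alpha).\tag{25}$$

Write $a(y)a(x)=X_0+X_1$ with $X_0=c_-(y)^*c_-(x)^*$. We have
$$\mathcal U_W(\omega)=\frac12\int W(y-x)\|(X_0+X_1)\Psi\|^2dy.$$
By Wick ordering and (7), $\|X_0\Psi\|^2=\|X_0\Omega\|^2+O(h^{1/2}+h)$.

In $\omega(X_0^*X_1)$, consider first the terms with one factor $c_+$. Moving $c_-^*$ to the left and using (25) bounds them by $C(h\log(1/\alpha))^{1/2}$. After integration, the term with two factors $c_+$ is $\pm\omega(b\,c_-(x)c_+(x))$, where $b=\int W(y-x)c_-(y)c_+(y)dy$. Here $\|b^*\Psi\|^2\le\|b\Psi\|^2+C\|W\|_2^2$, and (25) applies again.

All these errors sum to $O(P^{-1/2}\log(1/\alpha)(h^{1/2}+h))$. This is $O(P^{-1/4}h/\alpha)$, because $h\ge\alpha^2$.

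The remaining term $\|X_1\Psi\|^2$ is nonnegative. Under the additional hypothesis, it is at most $C(h^{1/2}+h)+O_\prec(h)$ by (7) and Lemma 2. ∎

Below, $\tau=CP^{-1/4}$ with a sufficiently large constant.

### 6.2 The lower bound in (5)

Take $m^2=\alpha P^{-5}$. Consider an almost optimal state in (1), for a cube of side $\ell$ and $d=1$.

**Passing to a torus.** Since $\hat v_0-\hat v\ge0$, the indirect energy of this part of the potential is at least $-\frac12\rho_F\ell^3\int_k(\hat v_0-\hat v)$. The Hartree energy of $W+v\ge0$ is at most $\frac12(\hat W+\hat v)(0)\rho_F^2\ell^3$.

Place the state on a torus of admissible side $L=\ell+\sqrt\ell+O(1)$. Its Coulomb energy is $O(\ell^5)$, so $\langle N^2\rangle=O(\ell^6)$. Periodizing the rapidly decaying potential $W+v$ therefore costs $o(1)$.

Averaging over translations gives a state $\omega$ of density $\rho_F+o(1)$ such that
$$\mathfrak e(\alpha)+o(1)\ge t(\omega)+\alpha\,\mathcal U_{W+v}(\omega)-\frac\alpha2(\hat W+\hat v)(0)\rho_F^2-\frac{\alpha\rho_F}2\int_k(\hat v_0-\hat v).\tag{26}$$

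**Removing large momenta.** Choose smooth functions $j_1,j_2\ge0$ at scale $B$, with $j_1^2+j_2^2=1$, $j_1=1$ on $|p|\le B$ and $j_1=0$ on $|p|\ge2B$. Let $\omega'$ be the localization of $\omega$ by $j_1$, and let $\rho'$ be its density. We claim that
$$\mathcal U_v(\omega')\le\mathcal U_v(\omega)+O_\prec(h).\tag{27}$$

Since $v\ge0$, we have $(j_1\otimes j_1)v(j_1\otimes j_1)\le\sum_{i,i'}(j_i\otimes j_{i'})v(j_i\otimes j_{i'})$. The right side has matrix elements $\hat v(k)J(p,k)J(p',-k)$, where
$$1-J(p,k)=\tfrac12\sum_i\big(j_i(p+k)-j_i(p)\big)^2.$$
The function $\hat v(1-J)$ is supported in $B/2\le|p|,|p+k|\le3B$.

On each dyadic shell $|k|\sim\lambda\ge m$, and on $|k|\le\lambda=m$, this function is smooth in $(p,k/\lambda)$ with derivatives $\prec1$. There are $O(\log(1/\alpha))$ such pieces. Hence its Fourier transform has $L^1$ norm $\prec1$. The same holds for $(1-J)\theta(|k|/P)$.

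Expanding $1-J(p,k)J(p',-k)$ now bounds the error in (27) by $O_\prec(\sup_{x,y}\|a(y)a_{\rm hi}(x)\Psi\|^2)$. Here $a_{\rm hi}$ contains the momenta $B/2\le|p|\le3B$. Split $a(y)$ at $|p|=3B$. In each piece, one factor has norm $\prec1$, and the other maps $\Psi$ to a vector of norm at most $h^{1/2}$. This proves (27).

**Comparison with the lattice.** The state $\omega'$ occupies only $|p|\le2B$, so it is also a lattice state. Momentum transfers are at most $P$, so they do not wrap around $\mathbb T$. With $V$ at coupling $\alpha$, normal ordering gives
$$\alpha\,\mathcal U_v(\omega')-\frac\alpha2\hat v(0)\rho_F^2=L^{-3}\omega'(V)-\frac\alpha2v(0)\rho'-\alpha\hat v(0)\rho_F(\rho_F-\rho').$$
Localization lowers $L^{-3}\omega(H_0)$ by at least $(P^6-1)(\rho_F-\rho')$. Half of this gain absorbs the last term, since $\alpha\hat v(0)=4\pi P^5$.

Combining (26), (27) and Lemma 7 yields
$$\mathfrak e(\alpha)\ge\tfrac35\rho_F+\frac\alpha2\int_k\hat W(S_0-\rho_F)-\frac{\alpha\rho_F}2\int_k\hat v_0+(1-\tau)\liminf_Le_L\Big(\frac\alpha{1-\tau}\Big)-\tau\alpha^2.$$
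Apply Proposition 1, and use $\int_k(\hat v_0-\hat v)S_0\lesssim m^2\log(1/m)$. This gives the lower bound in (5), with error $O(\tau\alpha^2\log(1/\alpha))$.

### 6.3 The upper bound in (5)

Take $m=1/\ell$, where $\ell\to\infty$ at fixed $\alpha$. Let $\omega$ be the lattice ground state at $g=\alpha/(1+\tau)$, with $L$ sufficiently large in terms of $\ell$. By (6), $|\nu|\lesssim m$.

**Embedding in the continuum.** Put $\mathbf M(p)=\prod_iM(p_i/B)$. The map of plane waves
$$e_p\mapsto\sum_{G\in8B\mathbb Z^3}\mathbf M(p+G)\,e_{p+G}$$
is an isometry from the lattice one-particle space into the continuum one. Transport $\omega$ by this isometry and average over translations. The resulting state $\omega'$ has density $\rho'=\bar\rho+\nu$ and occupies only $|p|\lesssim B$. By the choice of $\xi_1$, $\omega'(H_0)\le\omega(H_0)$.

Let $S'$ be the structure factor of $\omega'$, with the zero mode centered at $\rho'$. Then $S'(0)\le S(0)$. For $0<|k|\le P$,
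$$S'(k)=\|A_k(J)\Psi\|^2+\int_p\big(1-J(p,k)^2\big)\,\omega(a^*_{p+k}a_{p+k}),$$
where now $1-J(p,k)=\frac12\sum_G(\mathbf M(p+k+G)-\mathbf M(p+G))^2$.

Write $A_k(J)=\rho_k-k^2\Xi_k$. The symbol of $\Xi_k$ has derivatives $\prec1$ in $p$, and involves only momenta of modulus at least $2B$. Fourier expansion therefore gives $\|\Xi\|_P^2+\|\Xi^*\|_P^2\prec h$. The integral over $p$ above is $O_\prec(k^2h)$.

In the cross term $\omega(\rho_k^*\Xi_k)$, the operator $(\rho_k^+)^*$ involves only momenta of modulus at most $P+1$. So it commutes with $\Xi_k$, and it contributes $\prec h$ after integration over $k$. By Lemma 3(a), the rest contributes $\prec s_Ph^{1/2}$. Thus
$$\int_{k\ne0}\hat v\,|S'-S|\prec\alpha^{3/2}.$$

Together with Lemma 7 and Proposition 1, this gives
$$t(\omega')+\frac\alpha2\int_k(\hat W+\hat v)(S'-\rho')\le\tfrac35\rho_F+\frac\alpha2\int_kv_C(S_0-\rho_F)+\mathcal E(\alpha)+C\tau\alpha^2\log\frac1\alpha+o_\ell(1),\tag{28}$$
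and also
$$\alpha\int_{|k|\le k_0}\hat vS'\lesssim\alpha^2/P.\tag{29}$$

**Restricting to a ball.** Let $\mathcal O$ be the ball of radius $\ell$, and let $n=1_{\mathcal O}*\chi_{\sqrt\ell}$ with $\chi$ radially nonincreasing. Localize $\omega'$ by $\sqrt n$. The resulting state on $\mathbb R^3$ has density $\rho'n$ and kinetic energy $|\mathcal O|(t(\omega')+o_\ell(1))$. Its indirect Coulomb energy is
$$\frac\alpha2|\mathcal O|\int_kF_\ell\,(S'-\rho'),\qquad F_\ell(k)=\frac{4\pi}{k^2}\Big(y(0)+\int_0^\infty y'(r)\cos(|k|r)\,dr\Big).$$
Here $y(|x|)=(n*n)(x)/|\mathcal O|$, and $F_\ell$ is the Fourier transform of $y(|x|)/|x|$.

The function $y$ is nonincreasing, with $y(0)\to1$, $y'(0)=0$ and $\int|y''|\lesssim\ell^{-1/2}$. Hence $0\le F_\ell\lesssim\min(k^{-2},\ell^2)$, and $F_\ell\to v_C$ uniformly away from $k=0$. We compare $F_\ell$ with $\hat W+\hat v$ in two regions.

- On $|k|>k_0$, their difference tends to zero uniformly. Also $\int_k|S'-\rho'|\prec1$, because $\omega'$ occupies only momenta $|p|\lesssim B$.
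- On $|k|\le k_0$, we have $F_\ell\lesssim\hat v$. So the term containing $S'$ contributes $O(\alpha^2/P)$ by (29). The difference of the terms containing $\rho'$ tends to zero by dominated convergence.

The indirect energy per volume of the localized state is therefore at most the left side of (28), plus $C\alpha^2/P+o_\ell(1)$.

A dilation by a factor $1+O(1/\ell)$ changes $\rho'$ to $\rho_F$, and changes the energy per volume by $o_\ell(1)$. The state is then admissible in (1). Letting $\ell\to\infty$ gives the upper bound in (5).

Both bounds have error $O(\alpha^{2+\varepsilon/4}\log(1/\alpha))$. This proves (5), and hence the theorem, with $\delta_0=\varepsilon/5$. ∎
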